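# Imperfect Monitoring and Limit Equilibrium Payoffs in Repeated Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the equilibrium payoff set of a finite repeated game, with complete information and imperfectly observed actions, must converge as the discount factor $\delta$ tends to one. We first prove that it always converges outside a meagre set of discount factors. We then show that the exceptional set cannot be removed. In a 2-player game with full-support private monitoring, the only Nash equilibrium payoff is $(0,0)$ unless $\delta^N=1/2$ for some integer $N$, in which case $(1,1)$ is a sequential equilibrium payoff. A second example has four players and deterministic public signals. Hence the convergence of perfect public equilibrium payoffs extends neither to Nash nor to sequential equilibria.

## 1 Introduction

The theory of repeated games usually describes what patient players can achieve by a single set, the limit of the discounted equilibrium payoff sets. This paper is about the existence of that set. A fixed, commonly known finite game is repeated, and after each period every player receives a signal about the actions played. We write $E_\delta$ and $E'_\delta$ for the sets of Nash and sequential equilibrium payoffs with discount factor $\delta$. Limits are taken for the Hausdorff distance as $\delta\to1$.

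When actions are observed, the limit is given, under mild conditions, by the Folk theorems of Fudenberg and Maskin (1986) and Sorin (1986). Forges, Mertens and Neyman (1986) showed that some condition is needed for this description. When signals are public, perfect public equilibria have a recursive structure (Abreu *et al.*, 1990). The limit of their payoffs was characterized by Fudenberg and Levine (1994) under a dimension condition, and by Fudenberg, Levine and Takahashi (2007) for general stage games. Hörner and Takahashi (2016) give rates of convergence.

The recursive structure is lost when players use their private information. Even with public signals, doing so can enlarge the set of equilibrium payoffs (Mailath *et al.*, 2002; Kandori and Obara, 2006). With private signals, Folk theorems identify the limit under assumptions on the monitoring (Hörner and Olszewski, 2006; Sugaya, 2022). Renault and Tomala (2011) survey the properties that hold for every signalling structure. In that generality, the equilibrium payoff sets of the finitely repeated games converge, because equilibria can be concatenated. The discounted sets need not be monotone, even near $\delta=1$ (Yamamoto, 2010). To our knowledge, whether they always converge has remained open.

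For stochastic games, Renault and Ziliotto (2014, 2020) showed that convergence can fail. Their idea is to set a discrete quantity against the continuously varying discount factor, and to let incentives magnify the mismatch. In their first example the quantity is a date of absorption, and an extra equilibrium exists exactly when $\delta^N=1/2$. In their hidden stochastic games it is a posterior belief confined to a geometric grid. Both constructions need a state variable with absorbing states, and imperfectly observed actions are left outside their study.

We carry this idea over to repeated games, and answer the question negatively:

- With two players and full-support private monitoring, neither $E_\delta$ nor $E'_\delta$ need converge (Theorem 3.1).
- The same is true with four players and deterministic public signals (Theorem 3.2).
- In every game, both sets converge once a meagre set of discount factors is deleted (Proposition 2.2).

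The difficulty is that nothing is irreversible in a repeated game. A player who takes a gain today can normally repay it in instalments, and patient players can adjust the instalments to any exact present value (Sorin, 1986; Fudenberg and Maskin, 1991). No arithmetic condition on $\delta$ then survives. We replace the absorbing state by a piece of private information that is destroyed when it is used. In the first example, the possible posterior beliefs force each debt to be repaid at one deterministic date, and the equation $\delta^N=1/2$ reappears.

Several other ingredients come from earlier work. Correlation produced by signals is studied by Lehrer (1991), and is treated as an exhaustible resource by Gossner and Tomala (2007). Lemma 4.1 is related to the extremal role of single coordinates for noisy bits (Witsenhausen, 1975). The second example uses a player held at his minmax level, as in Forges *et al.* (1986), and the jointly controlled lotteries of Aumann and Maschler (1995). Splitting a repeated game into independent threads is a device of Ellison (1994), and the category argument of Proposition 2.2 is of the type used by Kingman (1963).

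Section 2 presents the model and the positive result, whose proof is in the Appendix. Section 3 states the two theorems, which are proved in Sections 4 and 5. The proofs are self-contained.

## 2 Repeated Games with Signals

There are finitely many players. Player $i$ has a finite action set $A_i$, a finite signal set $Y_i$ and a payoff function $u_i:A\to\mathbb R$, where $A=\prod_iA_i$. In each period the players choose their actions simultaneously, and a profile of signals is drawn from a distribution that depends only on the current action profile. Each player remembers his own actions and signals, and observes nothing else. In particular, stage payoffs are not announced and there is no correlation device. Monitoring is *public* if all players always receive the same signal.

Given a finite or infinite sequence $w=(w_t)$ of positive weights with finite sum, $\Gamma(w)$ is the game in which each player maximizes the expected $w$-weighted average of his stage payoffs. The $\delta$-discounted game, for $\delta\in(0,1)$, corresponds to $w_t=\delta^{t-1}$.

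Sequential equilibrium is understood as in Kreps and Wilson (1982). Strategies and beliefs are pointwise limits of completely mixed strategies and their Bayesian beliefs, and each player's strategy is optimal after each of his private histories. We have $E'_\delta\subset E_\delta$.

**Lemma 2.1.** *Partition the periods into blocks $B_j$, and let $v^j$ be a Nash (resp. sequential) equilibrium payoff of $\Gamma((w_t)_{t\in B_j})$. Then the average of the $v^j$, with weights $\sum_{t\in B_j}w_t$, is a Nash (resp. sequential) equilibrium payoff of $\Gamma(w)$.*

We use three special cases.

**(a)** With singleton blocks, every Nash equilibrium payoff of the stage game is in $E'_\delta$.

**(b)** With the residue classes modulo $n$ as blocks, $E_\delta\subset E_{\delta^{1/n}}$ and $E'_\delta\subset E'_{\delta^{1/n}}$.

**(c)** Let $v$ be a sequential equilibrium payoff of the two-period game $\Gamma(1,\kappa)$, and suppose $\delta^N=\kappa$. Then $v\in E'_\delta$. To see this, cut time into intervals of length $2N$, and pair each period $s$ in the first half of an interval with period $s+N$.

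**Proposition 2.2.** *Let $F_\delta$ stand for either $E_\delta$ or $E'_\delta$. There exist a non-empty compact convex set $L$ and a meagre set $Z\subset(0,1)$ such that:*

1. *$\max_{v\in L}d(v,F_\delta)\to0$ as $\delta\to1$;*
2. *$F_\delta\subset L$ for all $\delta\notin Z$.*

*In particular, $F_\delta\to L$ as $\delta\to1$ outside $Z$.*

So convergence can fail in only one way: some equilibrium payoffs must exist for exceptional discount factors and not for typical ones. We now show that this happens.

## 3 Repeated Games without a Limit Set

Put $\Delta=\{2^{-1/N}:N\ge1\}$. This set contains discount factors arbitrarily close to 1.

**Theorem 3.1.** *There exists a 2-player repeated game with the following properties.*

1. *Player 1 has four actions and observes nothing. Player 2 has five actions and observes a binary signal, which has full support under every action profile.*
2. *For $\delta\notin\Delta$, $E_\delta=E'_\delta=\{(0,0)\}$. For $\delta\in\Delta$, $(1,1)\in E'_\delta$. Hence neither $E_\delta$ nor $E'_\delta$ converges.*
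3. *Perturb each payoff by less than $1/100$, subject only to the four equalities (1) of Section 4.2. Then there exist $\kappa\in(0,1)$ and payoffs $v^0\neq v^1$ such that $v^1\in E'_\delta$ if $\delta^N=\kappa$ for some integer $N\geq 1$, and $E_\delta=E'_\delta=\{v^0\}$ otherwise.*

**Theorem 3.2.** *There exists a 4-player repeated game with the following properties.*

1. *Monitoring is public, and the signal is a deterministic function of the action profile.*
2. *For every transcendental $\delta$, $E_\delta=E'_\delta=\{(0,0,0,0)\}$. For $\delta\in\Delta$, $(0,0,0,1)\in E'_\delta$. Hence neither $E_\delta$ nor $E'_\delta$ converges.*

The examples have the following limitations.

1) The exceptional discount factors form a countable set. By Proposition 2.2, they must in any case form a meagre set. Moreover, by (a), a converging selection always exists. The disjoint squares obtained by Renault and Ziliotto for hidden stochastic games therefore have no counterpart here.

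2) The examples are not robust to public randomization, and no example can be. With such a device, an equilibrium for $\delta_0$ can be used for any $\delta>\delta_0$ by restarting it with probability $1-\delta_0/\delta$ after each period. The payoff sets then increase with $\delta$.

3) Both stage games contain ties. We do not know whether convergence holds for generic payoffs, or under public monitoring with two or three players.

## 4 Proof of Theorem 3.1

We begin with a statistical problem, build a stage game around it, and then study its repetition. We often write $\pm$ for $\pm1$.

### 4.1 A guessing problem

Let $a_1,\dots,a_n,b$ be random variables in $\{-1,1\}$, with an arbitrary joint law. An observer sees $y_s=a_s\xi_s$ for $s=1,\dots,n$. The $\xi_s$ are i.i.d., independent of $(a_1,\dots,a_n,b)$, and equal to $1$ with probability $3/4$ and to $-1$ otherwise. Put $m(y)=\mathbb E[b\mid y]$, and write $y_{-s}$ for the signals other than $y_s$.

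The next lemma says that if the observer's confidence about $b$ is always close to what one signal can provide, then his guess is either constant or based on exactly one signal.

**Lemma 4.1.** *Assume that $0.48\le|m(y)|\le0.52$ for all $y\in\{-1,1\}^n$, and that $m$ takes both signs. Then there exist $s$ and $\epsilon\in\{-1,1\}$ such that:*

1. *the sign of $m(y)$ is $\epsilon y_s$ for all $y$;*
2. *$\mathbb E[\epsilon a_sb]\ge 11/12$;*
3. *$|\mathbb E[a_s\mid y_{-s}]|\le1/5$ for all $y_{-s}$.*

**Proof.** The sign of $m$ changes along some edge of the cube, say in direction $s$. Write $y=(z,y_s)$ with $z=y_{-s}$, and call $z$ *good* if $m(z,+)>0>m(z,-)$. Replacing $b$ by $-b$ if necessary, we may assume that some $z$ is good. We prove the statement with $\epsilon=1$.

Let $\rho(y)=\frac{1+m(y)}{1-m(y)}$ be the posterior odds of $b=1$. Either $\rho(y)$ or its inverse lies in $[37/13,19/6]$, according to the sign of $m(y)$. Hence the ratio $Q(z)=\rho(z,+)/\rho(z,-)$ satisfies
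$$Q(z)\ge(37/13)^2>8.1\ \text{ if $z$ is good},\qquad Q(z)\le \frac{19/6}{37/13}<1.2\ \text{ otherwise}.$$
Define
$$p(z)=\mathbb P(a_s=-1\mid b=1,\,y_{-s}=z),\qquad q(z)=\mathbb P(a_s=1\mid b=-1,\,y_{-s}=z).$$
Bayes' rule gives
$$Q(z)=\phi(p(z))\,\phi(q(z)),\qquad\text{where }\ \phi(p)=\frac{3-2p}{1+2p}.$$
The function $\phi$ is positive and decreasing on $[0,1]$, with $\phi(0)=3$. If $z$ is good, both factors are therefore at least $2.7$, which gives $p(z),q(z)\le3/74<1/24$.

Let $z'$ differ from a good $z$ in one coordinate. Given $(a_1,\dots,a_n,b)$, the likelihoods of $z$ and $z'$ differ by a factor $3$ or $1/3$. So $p(z')\le9p(z)\le3/8$, and likewise $q(z')\le3/8$. Then $Q(z')\ge(9/7)^2>1.2$, and $z'$ is good. Since the cube is connected, every $z$ is good. This proves 1.

We now have $\mathbb P(a_s\ne b\mid y_{-s}=z)\le1/24$ for all $z$, which proves 2.

Finally, put $x=\mathbb E[a_s\mid y_{-s}=z]$ and $x'=\mathbb E[b\mid y_{-s}=z]$. The last bound gives $|x'-x|\le1/12$. Since $|m(y)-y_s/2|\le0.02$ and $\mathbb E[y_s\mid y_{-s}=z]=x/2$, we also have $|x'-x/4|\le0.02$. Thus $\frac34|x|\le\frac1{12}+0.02$, which proves 3. $\square$

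### 4.2 A stage game

Player 1 chooses a *mode*, $H$ (hard) or $S$ (soft), and a *bit* $a\in\{-1,1\}$. Player 2 either makes a *guess* $r\in\{-1,1\}$, or chooses one of three *exits* $O,O_+,O_-$. Player 1 observes nothing. Player 2 observes a signal equal to $a$ with probability $3/4$ and to $-a$ with probability $1/4$. The payoffs are:

| | guess $+$ | guess $-$ | $O$ | $O_+$ | $O_-$ |
|---|---|---|---|---|---|
| $(H,+)$ | $(3,4)$ | $(3,0)$ | $(-1,\,2.98)$ | $(-1,\,4.98)$ | $(-1,\,-3.02)$ |
| $(H,-)$ | $(-1,0)$ | $(7,4)$ | $(-2,\,2.98)$ | $(-2,\,-3.02)$ | $(-2,\,4.98)$ |
| $(S,+)$ | $(3,-4)$ | $(3,-4)$ | $(0,0)$ | $(0,-1)$ | $(0,-1)$ |
| $(S,-)$ | $(-1,-4)$ | $(7,-4)$ | $(-1,0)$ | $(-1,-1)$ | $(-1,-1)$ |

Against a guess, the mode is irrelevant to player 1:
$$u_1((H,a),r)=u_1((S,a),r)=:k(a,r)\qquad\text{for all }a,r\in\{-1,1\}.\tag{1}$$
From now on, we allow any perturbation of the payoffs by less than $1/100$ that preserves (1). Define
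$$d(a)=u_1((S,a),O),\qquad \bar k(a,b)=\tfrac34k(a,b)+\tfrac14k(a,-b).$$
Thus $\bar k(a,b)$ is the payoff of the bit $a$ against a guess that is a noisy copy of $b$. Without perturbation, $\bar k(+,+)=\bar k(+,-)=3$, $\bar k(-,+)=1$ and $\bar k(-,-)=5$.

We only use (1) and the following properties.

**(A)** Against each exit, $(S,a)$ is strictly better than $(H,a)$ for player 1.

**(B)** For each $b$, both $k(\cdot,b)$ and $\bar k(\cdot,b)$ have their unique maximum at $b$. Moreover $d(+)>d(-)$ and $\bar k(-,-)>\bar k(+,+)$.

**(C)** If player 1 is surely soft, $O$ is the unique best reply. If he is surely hard and his bit has mean $r/2$, the guess $r$ is a best reply.

**(D)** If a guess $r$ is a best reply to a mixed action whose bit has mean $m$, then $|rm-1/2|\le0.02$.

Properties (A), (B) and the first half of (C) are read from the table. In the second half of (C), the unperturbed payoff of $r$ is $3$, and every other action yields at most $2.98$.

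For (D), consider the unperturbed game and a bit $a$. In either mode, $O$ beats the guess $r$ by at least $1-2ar-0.02$, and $O_r$ beats it by at least $2ar-1-0.02$. After perturbation, one of these two exits therefore beats $r$ in expectation by at least $|2rm-1|-0.04$. This proves (D).

The profile $((S,+),O)$ is a Nash equilibrium of the stage game. Call its payoff $v^0$, and set
$$\kappa=\frac{d(+)-d(-)}{\bar k(-,-)-\bar k(+,+)}.$$
Without perturbation, $v^0=(0,0)$ and $\kappa=1/2$. In general, $0.48<\kappa<0.52$.

### 4.3 A two-period equilibrium

**Lemma 4.2.** *The following is a sequential equilibrium of $\Gamma(1,\kappa)$. In period 1, player 1 is soft and draws his bit uniformly, and player 2 plays $O$. In period 2, player 1 is hard and repeats his bit, and player 2 guesses the signal he has received.*

**Proof.** Every signal has positive probability, so beliefs are given by Bayes' rule. The actions of player 2 have no effect on the future, and they are stage best replies by (C).

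In period 2, repeating the bit in the hard mode is optimal for player 1, by (1) and (B). In period 1, the soft mode is optimal by (A). The bit $a$ then yields the total $d(a)+\kappa\,\bar k(a,a)$, which does not depend on $a$ by the definition of $\kappa$. $\square$

Call $v^1$ the payoff of this equilibrium. Without perturbation,
$$v^1=\tfrac23\left(-\tfrac12,0\right)+\tfrac13(4,3)=(1,1).$$
In general $v^1\ne v^0$, since player 2 gets more than $0.9$ in $v^1$ and less than $0.01$ in $v^0$.

### 4.4 The repeated game

**Proposition 4.3.** *Assume that $w_t\ne\kappa w_s$ for all $s<t$. Then every Nash equilibrium of $\Gamma(w)$ plays $((S,+),O)$ almost surely in every period.*

**Proof.** Fix a Nash equilibrium. Since player 1 observes nothing, his strategy amounts to a random sequence of actions $x=(x_t)$, independent of the noise in the signals. Let $a_t$ be the bit of $x_t$, and $y_t$ the signal of period $t$. Let $\tau_t(y_{<t})$ be the law of player 2's action in period $t$ given the earlier signals. It is determined by his strategy alone.

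Player 2 influences neither the signals nor the actions of player 1, and every $y_{<t}$ has positive probability. So for all $t$ and all $y_{<t}$, the mixed action $\tau_t(y_{<t})$ is a best reply to the conditional law of $x_t$ given $y_{<t}$. As for player 1, the sequence $x$ almost surely maximizes, among all action sequences, the function
$$U(x)=\sum_tw_t\,\mathbb E\big[u_1(x_t,\tau_t(y_{<t}))\,\big|\,a_{<t}\big].$$

*Step 1: active and passive periods.* Call period $t$ *active* if player 2 surely guesses after every $y_{<t}$, and *passive* otherwise.

In a passive period, an exit has positive probability whatever the past bits. By (1) and (A), switching from $H$ to $S$ in that period strictly increases $U$, since it changes no signal. So player 1 is almost surely soft. By (C), player 2 then plays $O$ after every $y_{<t}$.

*Step 2: the guesses.* Let $t$ be active, and put $m_t=\mathbb E[a_t\mid y_{<t}]$. By (D), we always have $0.48\le|m_t|\le0.52$, and player 2 guesses the sign of $m_t$. Either this guess is a constant $r_t$, or Lemma 4.1 applies with $b=a_t$. In the second case the guess is $\epsilon_ty_{s(t)}$ for some period $s(t)<t$, which we call the *source* of $t$.

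*Step 3: a source is passive and is used only once.* Let $s=s(t)$. Averaging point 3 of Lemma 4.1 gives $|\mathbb E[a_s\mid y_{<s}]|\le1/5$. By Step 2, period $s$ is not active.

Suppose that $s$ is also the source of some $t'>t$. Point 3 of the lemma, applied at $t'$, gives $|\mathbb E[a_sy_t]|\le1/5$. But point 2, applied at $t$, gives
$$|\mathbb E[a_sy_t]|=\tfrac12|\mathbb E[a_sa_t]|\ge\tfrac{11}{24},$$
a contradiction.

*Step 4: the indifference condition.* For every sequence $x$ that is soft in all passive periods,
$$U(x)=\sum_{t\text{ passive}}w_t\,d(a_t)+\sum_{\substack{t\text{ active,}\\ \text{constant guess}}}w_t\,k(a_t,r_t)+\sum_{\substack{t\text{ active,}\\ \text{with a source}}}w_t\,\bar k(a_t,\epsilon_ta_{s(t)}).$$
By Step 3, the bit of an active period appears in only one term.

If $t$ is active with a constant guess, (B) forces $a_t=r_t$ almost surely. Then $|m_t|=1$, contrary to Step 2.

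If $t$ is active with source $s$, (B) forces $a_t=\epsilon_ta_s$ almost surely. The bit $a_s$ appears only in the terms of periods $s$ and $t$, so it almost surely maximizes
$$a\mapsto w_s\,d(a)+w_t\,\bar k(\epsilon_ta,\epsilon_ta).$$
Since $|\mathbb E[a_s]|\le1/5$, both values of $a$ are maximizers. This reads
$$w_s\big(d(+)-d(-)\big)=\epsilon_t\,w_t\big(\bar k(-,-)-\bar k(+,+)\big).$$
By (B), we get $\epsilon_t=1$ and $w_t=\kappa w_s$, contrary to the assumption.

All periods are therefore passive. Since $d(+)>d(-)$, player 1 always plays $(S,+)$. $\square$

If $\delta^N\ne\kappa$ for all $N\geq1$, Proposition 4.3 and (a) give $E_\delta=E'_\delta=\{v^0\}$. If $\delta^N=\kappa$, Lemma 4.2 and (c) give $v^1\in E'_\delta$. This proves Theorem 3.1.

**Remark 4.4.** In the unperturbed table, subtract 1 from the payoff of player 1 whenever his bit is $-$ and player 2 exits. Then (1) and (A)–(D) still hold, now with $\kappa=1$. Hence $E_\delta=\{(0,0)\}$ for every $\delta\in(0,1)$, whereas $(3/2,3/2)$ is a sequential equilibrium payoff of every undiscounted repetition of even length. Finite repetition can thus support payoffs that no discounted game comes close to.

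## 5 Proof of Theorem 3.2

Here players 1 and 2 create secret bits, and player 3 makes sure that whatever they reveal is unpredictable to an outsider. The danger is that a public signal could serve as a randomization device. To prevent this, we let player 1 manipulate the signal at no cost.

### 5.1 A stage game with public signals

The letters $a,b,c,z,\gamma$ range over $\{-1,1\}$.

- Player 1 chooses a *move* $K_a$ (key), $R_c$ (reveal) or $M_z$ (manipulate), and a *bet* $\beta_1\in\{-1,0,1\}$.
- Player 2 chooses a move $K_b$ or $R_c$, and a bet $\beta_2\in\{-1,0,1\}$.
- Player 3 either *opens*, *closes*, or makes a *forecast* $\gamma$.
- Player 4 has a single action.

The move $M_z$ counts as $K_{zb}$ when player 2 plays $K_b$, and as $R_c$ when player 2 plays $R_c$. The moves obtained after this substitution are called *effective*. The public signal and the payoffs of players 1 and 2 are as follows.

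| Player 3 | Effective moves | Signal | $u_1$ | $u_2$ |
|---|---|---|---|---|
| does not open | any | $\emptyset$ | $\lvert\beta_1\rvert-1$ | $0$ |
| opens | $(K_a,K_b)$ | $(K,ab)$ | $a+\beta_1b$ | $a+\beta_2a$ |
| opens | $(R_c,R_c)$ | $(R,c)$ | $-2c$ | $-2c$ |
| opens | any other pair | $\times$ | $-3$ | $-3$ |

Call the actions of players 1 and 2 *regular* if both bets are $0$ and the actual moves have the form $(K_a,K_b)$ or $(R_c,R_c)$. In particular, $M_z$ is never regular. The payoff of player 3 is:

- if he opens, $0$ when the actions are regular and $-1$ otherwise;
- if he closes, $0$;
- if he forecasts $\gamma$, $\gamma c$ when the actions are regular with moves $(R_c,R_c)$, and $0$ otherwise.

Player 4 gets $1$ if player 3 opens, and $0$ otherwise.

The stage game has a Nash equilibrium with payoff $(0,0,0,0)$: player 1 plays $(K_+,1)$, player 2 plays $(K_+,0)$ and player 3 closes. We call it the *closed* equilibrium.

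### 5.2 A two-period equilibrium

**Lemma 5.1.** *$(0,0,0,1)$ is a sequential equilibrium payoff of $\Gamma(1,1/2)$.*

**Proof.** In period 1, player 3 opens, and players 1 and 2 play $K_a$ and $K_b$ with $a$ and $b$ uniform. After a signal $(K,z)$, player 3 opens again. Player 1 then plays $R_a$ if he played $K_a$, and $M_+$ if he played $M_z$. Player 2 plays $R_{zb}$ if he played $K_b$. All these moves come with the bet $0$. After any other signal, the closed equilibrium is played. The payoff of this profile is $(0,0,0,1)$.

The closed equilibrium is sequentially rational for any beliefs. After $(K,z)$, each possible private history has positive probability given the strategies of the others, so beliefs follow from Bayes' rule. Players 1 and 2 then expect to coordinate, which yields at least $-2$, whereas a mismatch yields $-3$. Player 3 expects regular actions with a uniform $c$, so all his actions yield $0$.

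In period 1, bets have mean zero. A $K$-move by player 1 or 2, or an $M$-move by player 1, yields $a+\frac12(-2a)=0$ apart from the bet, where $K_a$ is the effective move of player 1. An $R$-move yields $-3$. Player 3 gets $0$ from every action. So no deviation is profitable. $\square$

### 5.3 The repeated game

**Proposition 5.2.** *If $\delta$ is transcendental, then in every Nash equilibrium of the $\delta$-discounted game, player 3 almost surely never opens and the payoff is $(0,0,0,0)$.*

**Proof.** Fix a Nash equilibrium, and put $w_t=\delta^{t-1}$.

*Step 1: player 3 opens if and only if $\beta_1=0$, and the actions are then regular.* Bets do not affect the signal. So in period $t$, player 1 can replace any bet $0$ by a uniform bet in $\{-1,1\}$, and continue as if he had not done so. This gains $w_t$ times the probability that $\beta_1=0$ and player 3 does not open. That probability must be zero.

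It follows that forecasts earn nothing, and that the stage payoffs of player 3 are almost surely nonpositive. Since he can secure $0$ by closing, they are almost surely $0$. Hence, whenever he opens, the actions are almost surely regular, and in particular $\beta_1=0$.

*Step 2: the record.* The *outcome* of a period is $\emptyset$ if player 3 does not open, and the pair of effective moves otherwise. The *record* is the sequence of past outcomes. On the equilibrium path, players 1 and 2 can each read the record from their own moves and the signals.

Fix a record $h$ of positive probability. It determines the past signals. The set of action histories that produce it is a product over the players, even when the moves $M_z$ are allowed. The probability of each such history is also a product, with one factor for each player's strategy. We deduce:

> $(*)$ Given $h$, the current actions of the players are independent, and the conditional law of each player's action depends only on his own strategy.

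By Step 1, the events "player 3 opens" and "$\beta_1=0$" coincide. By $(*)$ they are independent given $h$, so their conditional probability is $0$ or $1$.

Suppose it is $1$. The support of the moves of players 1 and 2 is then a product set of regular pairs. So either both play the same deterministic move $R_c$, or both play $K$-moves $K_a,K_b$. In the second case $\mathbb E[b\mid h]=0$, since otherwise player 1 would gain by betting after $h$. Likewise $\mathbb E[a\mid h]=0$.

Thus, after each record, the next outcome is either deterministic or uniform over the four pairs $(K_a,K_b)$. In particular, **every record has rational probability**.

Players 1 and 2 receive the same stage payoff $g_t$. It equals $0$, $a$ or $-2c$ when the outcome is $\emptyset$, $(K_a,K_b)$ or $(R_c,R_c)$ respectively.

*Step 3: $g_t$ has mean zero given the signals of the earlier periods.* The $K$-outcomes contribute zero by Step 2. For the $R$-outcomes, player 3 could follow his strategy before period $t$, make a forecast $\gamma$ depending on the past signals in period $t$, and close forever after. By Step 1, this yields $w_t\,\mathbb E[\gamma\,c\,\mathbf 1_{\{R\text{-outcome at }t\}}]$. This quantity must be nonpositive for every such $\gamma$, so the $R$-outcomes also contribute zero.

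*Step 4: $G=\sum_tw_tg_t$ is almost surely zero.* We have $\mathbb E[G]=0$ by Step 3. By martingale convergence, it suffices to show that the conditional expectation of $G$ given the record never changes. It can change only after a record $h$, in some period $t$, at which $K$-moves are played. For such an $h$, write
$$\mathbb E\Big[\sum_{s\ge t}w_sg_s\ \Big|\ h,\ (K_a,K_b)\Big]=f_0+f_1a+f_2b+f_3ab .$$
The equilibrium continuation payoff of players 1 and 2 after $h$ is $f_0$.

Player 1 can play $(K_a,0)$ for sure after $h$, and from then on use in each period the equilibrium conditional law of his action given the record. By $(*)$, the later transitions of the record are unchanged, and his continuation payoff is $f_0+f_1a$. Hence $f_1=0$. The same deviation for player 2 gives $f_2=0$.

Player 1 can also play $(M_z,0)$ after $h$. The outcome is then $(K_{zb},K_b)$ with $b$ uniform. He no longer knows the record, but he does not need it. In every later period, let him choose uniformly between $M_+$ and $M_-$, and independently make a uniform bet in $\{-1,1\}$.

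By $(*)$ and induction, players 2 and 3 respond to each record as they do in equilibrium. Against $R_c$, the effective move of player 1 is $R_c$. Against $K_b$, it is a uniform $K$-move independent of $b$. So the record again has its equilibrium transitions. His bets have mean zero when player 3 opens, and his payoff is $0$ when player 3 does not open. The deviation therefore yields $f_0+f_3z$, and $f_3=0$.

*Step 5: a polynomial equation.* Let $\pi$ be a sequence of $t$ public signals, and let $\mathbf 1_\pi$ indicate that the first $t$ signals are $\pi$. By Steps 4 and 3,
$$0=\mathbb E[G\,\mathbf 1_\pi]=\sum_{s=1}^t\delta^{s-1}\,\mathbb E[g_s\mathbf 1_\pi].$$
The coefficients are rational by Step 2. Since $\delta$ is transcendental, they all vanish. If $\pi$ ends with $(R,c)$, the last coefficient is $-2c\,\mathbb P(\pi)$, so $\mathbb P(\pi)=0$. Thus $R$-outcomes never occur.

The $g_t$ are then martingale differences with respect to the record, and
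$$0=\mathbb E[G^2]=\sum_tw_t^2\ \mathbb P(K\text{-outcome at }t).$$
So $K$-outcomes never occur either. Player 3 never opens, and all payoffs are $0$. $\square$

For transcendental $\delta$, Proposition 5.2 and (a) give $E_\delta=E'_\delta=\{(0,0,0,0)\}$. For $\delta\in\Delta$, Lemma 5.1 and (c) give $(0,0,0,1)\in E'_\delta$. Both kinds of discount factors accumulate at 1, and Theorem 3.2 follows.

## 6 Appendix

**Proof of Lemma 2.1.** Let $\sigma^j$ be an equilibrium with payoff $v^j$ in the game on $B_j$. In a period of $B_j$, let each player apply $\sigma^j$ to his own actions and signals from the earlier periods of $B_j$. This profile has the stated payoff.

Suppose that a player deviates. The play of his opponents in $B_j$, and the signals in $B_j$, depend on the deviation only through his actions in $B_j$. In the game on $B_j$ alone, he could reproduce these actions by simulating the other blocks with private randomization. So his payoff from $B_j$ is at most his equilibrium payoff there. Summing over $j$ proves the statement for Nash equilibria.

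For sequential equilibria, combine in the same way the completely mixed profiles that approximate the $\sigma^j$. The blocks are then independent, so the belief at each private history is a finite product of beliefs, one for each block already begun. Along a subsequence these products converge, and the factors of the unfinished blocks tend to the given equilibrium beliefs. With the limit beliefs, the simulation argument applies from any private history onwards. It reduces sequential rationality to sequential rationality within each block. $\square$

**Proof of Proposition 2.2.** The correspondence $\delta\mapsto F_\delta$ is bounded and has a closed graph on $(0,1)$. Indeed, strategy profiles form a compact metrizable space for pointwise convergence, and so do consistent pairs of strategies and beliefs. Payoffs and continuation payoffs are jointly continuous in these objects and in $\delta$, so the equilibrium inequalities pass to the limit.

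Define
$$L=\{v:\ d(v,F_\delta)\to0\text{ as }\delta\to1\}.$$
This set is non-empty by (a), and bounded. The functions $d(\cdot,F_\delta)$ are 1-Lipschitz, so $L$ is closed and the convergence is uniform on $L$. This proves point 1.

Applied to the odd and the even periods, Lemma 2.1 shows that $(v+\delta v')/(1+\delta)\in F_\delta$ whenever $v,v'\in F_{\delta^2}$. So $L$ contains the midpoint of any two of its points. Being closed, it is convex.

For each closed ball $B$ with rational centre and positive rational radius, put
$$D_B=\{\delta\in(0,1):F_\delta\cap B\ne\emptyset\}.$$
This set is closed in $(0,1)$, and by (b) it is stable under $\delta\mapsto\delta^{1/n}$. Suppose it contains an interval $[\delta_1,\delta_2]$ with $\delta_1<\delta_2$. Then it contains $[\delta_1^{1/n},\delta_2^{1/n}]$ for every $n$. For large $n$ we have $\delta_1^{1/(n+1)}\le\delta_2^{1/n}$, so consecutive intervals overlap. Hence $D_B$ is either nowhere dense or contains all discount factors close enough to 1.

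Let $Z$ be the union of the sets $D_B$ that are nowhere dense. It is meagre, so its complement is dense. Take $\delta\notin Z$ and $v\in F_\delta$. For every rational ball $B$ containing $v$ we have $\delta\in D_B$, so $D_B$ contains all discount factors close enough to 1. Therefore
$$\limsup_{\delta'\to1}d(v,F_{\delta'})\le\operatorname{diam}B.$$
Since $B$ can be taken arbitrarily small, $v\in L$. This proves point 2. $\square$
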